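\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\grad}{\nabla}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\Dt}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\hh}{\mathfrak h}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[$L^p$ bounds and hydrodynamic singularities]{$L^p$ bounds and absence of hydrodynamic singularities for the Boltzmann equation}
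\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions of the space inhomogeneous Boltzmann equation which, wherever they are large, are close to some Maxwellian across one mean free path. No bound is assumed on their density, velocity or temperature. For $-2<\gamma\le 1$, with or without cut-off, we obtain a priori estimates in $L^p$ for arbitrarily large $p$. For $-2<\gamma<-1/3$, which includes very soft inverse power laws, we deduce that these solutions do not blow up.
\end{abstract}

\maketitle

\section{Introduction}

This article proves a new a priori estimate for the space inhomogeneous Boltzmann equation and uses it to exclude a class of singularities. The conditional regularity theory that began with \cite{S} shows, for a range of potentials, that a solution is smooth while its mass, energy and entropy densities are under control. It leaves open whether these densities can blow up. The singularities constructed so far from smooth localized perturbations \cite{BCGJVY,CGJSY,JSWZZ} require non physical potentials, and they are \emph{hydrodynamic}: the solution stays near a local Maxwellian whose parameters diverge. We show that for a range of physical soft potentials there is no singularity of this kind, whatever its geometry and its rate.

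The equation is
\begin{equation}\label{e:B}
f_t+v\cdot\grad_x f=Q(f,f),\qquad (t,x,v)\in[0,T)\times\T^3\times\R^3,
\end{equation}
where $\T^3=\R^3/\mathbb Z^3$ and
\[
Q(f,f)=\int_{\R^3}\int_{\partial B_1}(f'f'_*-ff_*)\,B\dd\sigma\dd v_*,\qquad v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma .
\]
With $\theta$ the angle between $v-v_*$ and $\sigma$, our standing assumption on the cross section is
\begin{equation}\label{e:kernel}
B=|v-v_*|^\gamma b(\cos\theta),\qquad -2<\gamma\le1,\qquad \inf b>0,\qquad \int_{\partial B_1}(1-\cos\theta)\,b\dd\sigma<\infty .
\end{equation}
This allows hard spheres and the non cut-off kernels $b\approx\theta^{-2-\nu}$, $0<\nu<2$. A repulsive force $r^{-s}$ gives $\gamma=(s-5)/(s-1)$ and $\nu=2/(s-1)$. It satisfies \eqref{e:kernel} when $s>7/3$, and it is very soft ($\gamma+\nu<0$) when $s<3$.

All our estimates are a priori. By a solution we mean a smooth positive function whose derivatives of all orders decay rapidly in $v$, and whose logarithm grows at most polynomially in $v$, locally uniformly in $t\in[0,T)$.

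Let $U=(\rho,u,\Theta)$ be the density, mean velocity and temperature of $f(t,x,\cdot)$. The collision frequency, the mean free path and the specific entropy (with the sign of $\int f\log f$) are
\[
\omega=\rho\,\Theta^{\gamma/2},\qquad \lambda=\Theta^{1/2}/\omega,\qquad h=\log(\rho\,\Theta^{-3/2}).
\]
We write $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $\vv=(1+|v|^2)^{1/2}$.

\begin{defn}
A point $(t,x)$ is \emph{$\eta$-hydrodynamic} if, with $h,u,\Theta,\lambda$ evaluated at $(t,x)$,
\[
\big|e^{-h}f(t,y,u+\Theta^{1/2}v)-M(v)\big|\le\eta\vv^{-12}\qquad\text{for all } |y-x|\le\lambda,\ v\in\R^3 .
\]
\end{defn}

In other words, the gas is near local equilibrium and its local Knudsen number is small. The condition is invariant under the scalings and the Galilean symmetry of the equation. It therefore does not restrict the size of $\rho$, $u$, $\Theta$ or $h$, which may change by arbitrary amounts over many mean free paths or many collision times.

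We fix an exponent $k\in(3+\gamma,12]$ and set $N(t,x)=\sup_v\vv^kf(t,x,v)$. For $\eta>0$ and $K\ge0$, our hypothesis is that
\begin{equation}\label{e:hyp}
\text{every point $(t,x)\in[0,T)\times\T^3$ with $N(t,x)>K$ is $\eta$-hydrodynamic.}
\end{equation}
The threshold $K$ is arbitrary, and nothing is asked of the solution below it.

\begin{thm}\label{t:Lp}
Assume \eqref{e:kernel} and let $3\le p<\infty$. There are $\eta>0$ and $C$, depending only on $B$, $k$ and $p$, such that every solution satisfying \eqref{e:hyp} obeys
\[
\|f(t)\|_{L^p(\T^3\times\R^3)}^p\le 2\,\|f(0)\|_{L^p(\T^3\times\R^3)}^p+CK^{p+1}t\qquad\text{for all } t\in[0,T).
\]
\end{thm}

For $K=0$ the estimate is uniform in time. Being homogeneous in $f$, it is also uniform in the Knudsen number. A direct computation, by contrast, only bounds the growth rate of the $L^p$ norm by a small multiple of $\omega$, which is of no use when the number of collisions tends to infinity.

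\begin{thm}\label{t:Linfty-intro}
Assume \eqref{e:kernel} with $-2<\gamma<-1/3$. There is $\eta>0$, depending only on $B$ and $k$, such that if a solution satisfies \eqref{e:hyp} for some $K$ and some $T<\infty$, then $\vv^kf$ is bounded in $[0,T)\times\T^3\times\R^3$.
\end{thm}

Theorem \ref{t:Linfty} contains a more general statement. It covers the whole range \eqref{e:kernel} for solutions of bounded temperature and for solutions that depend on one space variable.

For non cut-off kernels with $\gamma<0$, Golding, Henderson and Silvestre \cite[Theorem 1.3]{GHS} prove that a solution with rapidly decaying data can be continued past $T$ if $\int_0^T\|\vv^{3+\gamma}f\|_{L^\infty}\dd t<\infty$. Combining this with Theorem \ref{t:Linfty-intro} gives a necessary condition for any singularity.

\begin{cor}\label{c:kinetic}
Let $-2<\gamma<-1/3$ and $b\approx\theta^{-2-\nu}$ with $0<\nu<2$, for instance an inverse power law with $7/3<s<4$. Let $\eta$ be as in Theorem \ref{t:Linfty-intro}. If a solution cannot be continued past a finite time $T$, then there are points $(t_n,x_n)$ with $t_n\to T$ and $N(t_n,x_n)\to\infty$, none of which is $\eta$-hydrodynamic.
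\end{cor}

These results are conditional, and they do not settle the global regularity problem. They do not exclude a singularity that is far from equilibrium at the scale of the mean free path. Nor do they decide whether bounds on mass, energy and entropy alone suffice when $\gamma+\nu<0$.

\medskip
\noindent\textbf{Notation.} We set $\delta=p-1$. Constants $c$ and $C$, and those implicit in $\lesssim$ and $\approx$, depend only on $B$, $k$ and $p$. In the proof we choose, in this order, finitely many test functions, a large number $R\ge 1$, and $\eta$. The symbols $C_R$, $O(\eta)$ and $o(1)$ may depend on $R$ and on the test functions, but never on the solution, on $K$ or on the point. By $o(1)$ we mean a quantity that tends to zero with $\eta$. We always take $\eta$ small enough. Functions on $\T^3$ are regarded as periodic functions on $\R^3$. We fix $0\le\varphi\in C_c^\infty(B_1)$ with integral one and put $\varphi_r=r^{-3}\varphi(\cdot/r)$.

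\subsection{Comparison with previous results}

Silvestre \cite{S} derived an $L^\infty$ estimate from bounds on the macroscopic quantities when $\gamma+\nu>0$. Imbert and Silvestre \cite{IS} reached $C^\infty$ for $\gamma+\nu\in[0,2]$. For very soft potentials, the criteria in \cite{S,HST} ask for a bound on $f(t,x,\cdot)$ in some $L^p$ space, uniformly in $x$. The criterion in \cite{GHS} asks for a weighted $L^\infty$ bound. All of these limit the size of the solution, whereas \eqref{e:hyp} limits its shape. Unconditional results for large data are available in the space homogeneous case \cite{GS,ISV}, and for hard spheres in one space dimension \cite{Z}.

The closest work is \cite[Section 2]{GHS}. It considers solutions of the form ``local Maxwellian plus a lower order perturbation'', where the parameters of the Maxwellian solve the compressible Euler equations. The maximum principle for $h$ then bounds $f$. For $\gamma<-1/3$, the authors argue that this excludes radial, approximately self-similar implosions with locally finite mass and energy. The exponent $-1/3$, and the idea of playing the energy against a bound on $f$, come from there. Their discussion also covers $\gamma\le-2$, which ours does not. In our setting there is no Euler solution to compare with. Since $\eta$ is fixed, viscosity and heat conduction may act for infinitely many collision times before $T$, and the bound on $f$ is what has to be proved. This also separates Theorem \ref{t:Lp} from perturbation theory around a global Maxwellian \cite{GrS} or around a given smooth flow \cite{C}. The singular solutions in \cite{BCGJVY,CGJSY,JSWZZ} have $\gamma>\sqrt3$. They suggest that some upper restriction on $\gamma$ is needed in Theorem \ref{t:Linfty-intro}.

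Theorem \ref{t:Lp} is a kinetic counterpart of Tadmor's minimum entropy principle for the Euler equations \cite{T}, which rests on Harten's entropies $\rho F(h)$ \cite{H}. It is well known that these entropies are incompatible with Fourier's law \cite{HFM,GP}, since heat conduction can cool a dense region. Our main observation is that $\rho e^{\delta h}$ becomes a Lyapunov functional again once we subtract a suitable multiple of $e^{\delta h}\Theta^{-\gamma/2}\dv u$. This works when $\gamma>-2$ and the Prandtl number exceeds $1/2$. We prove the latter for every kernel satisfying \eqref{e:kernel}.

Several tools are borrowed. Square root fluctuations and normalized collision integrands come from the theory of fluid limits \cite{BGL,GSR}. Correctors that pair a moment with a gradient are standard in hypocoercivity \cite{K,G,DMS}. The bound on the Prandtl number uses the passage to pairs of particles from \cite{GS,ISV}, at the linearized level.

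\section{Preliminaries}

\subsection{Macroscopic quantities and frames}

A solution satisfies the local conservation laws of mass, momentum and energy, and the entropy identity
\begin{equation}\label{e:entropy}
\partial_t\int f\log f\dd v+\dv_x\int vf\log f\dd v=-D,\qquad D\ge\iiint B\Big(\sqrt{f'f_*'}-\sqrt{ff_*}\Big)^2\dd\sigma\dd v_*\dd v .
\end{equation}
For any point $z_0=(t_0,x_0)$ and any constant parameters $U=(\rho,u,\Theta)$, the function
\[
e^{-h}f\big(t_0+t/\omega,\ x_0+ut/\omega+\lambda x,\ u+\Theta^{1/2}v\big)
\]
solves the Boltzmann equation with the same kernel. We call it \emph{$f$ in the frame $(z_0,U)$}, and keep denoting it by $f$. The \emph{frame of $z_0$} is $(z_0,U(z_0))$. The \emph{neighborhood} of $z_0$ is the set $\{|t|,|x|\le10R\}$ in that frame, restricted to the times where $f$ is defined.

From now on we assume \eqref{e:hyp}. At an $\eta$-hydrodynamic point,
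\begin{equation}\label{e:N}
N\approx N_U:=e^h(1+|u|^2+\Theta)^{k/2}.
\end{equation}
The values of $N$ and $N_U$ always refer to the original variables.

\begin{lemma}\label{l:chain}
There is $C_0\ge 1$ such that for every $z_0\in\Omega:=\{N>C_0K\}$, in the frame of $z_0$,
\[
|f-M|\le C_R\,\eta\vv^{-12}\quad\text{throughout the neighborhood of } z_0 .
\]
\end{lemma}

\begin{proof}
Let $s\in[0,10R]$ be such that, in the frame of $z_0$, all points of $\{|t|,|x|\le s\}$ have $N>K$ and $|U-(1,0,1)|<1/10$. These points are hydrodynamic and have $\lambda\ge1/2$. Thus the conserved densities and their fluxes oscillate by at most $C\eta$ on the ball of radius $1/2$ around each of them. By the conservation laws, the convolutions of the densities with $\varphi_{1/2}$ have time derivatives of size at most $C\eta$. Hence $|U-(1,0,1)|\le CR\eta$ and $|f-M|\le CR\eta\vv^{-12}$ on this cylinder. By \eqref{e:N} we also have $N\ge cN(z_0)>2K$ there, if $C_0$ is large. Both conditions have improved, and they hold for $s=0$. By continuity they hold for $s=10R$.
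\end{proof}

We need versions of $\lambda$ and $N$ whose derivatives are under control.

\begin{lemma}\label{l:scale}
There are smooth positive functions $\tilde\lambda$ and $\tilde N\approx N$ on $\Omega$ such that at any $z_0\in\Omega$, in the frame of $z_0$,
\[
|\tilde\lambda-1|+|\grad_{t,x}\tilde\lambda|+|\grad_{t,x}\log\tilde N|=O(\eta).
\]
Here $\tilde\lambda$ changes frame as a length.
\end{lemma}

\begin{proof}
Let $U_s$ be the parameters of $\varphi_s*_xf$, and $\lambda_s$ the corresponding mean free path. In the frame of $z_0$ and for $s\in[1/2,2]$, Lemma \ref{l:chain} and the conservation laws show that $U_s-(1,0,1)$ and its first derivatives in $(s,t,x)$ are $O(\eta)$ at $z_0$. So the equation $s=\lambda_s$ has exactly one solution $\tilde\lambda$ in this interval. Put $\tilde N=N_{U_{\tilde\lambda}}$ and apply the implicit function theorem.
\end{proof}

Fix $C_1$ so large that every point of $\Omega$ with $\tilde N\ge C_1K$ has its neighborhood inside $\Omega$. Set
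\[
\Omega_j=\{z\in\Omega:\tilde N(z)>2^jC_1K\},\qquad j\ge1 .
\]
The neighborhood of a point of $\Omega_{j+1}$ lies in $\Omega_j$. If $K=0$, all these sets equal $[0,T)\times\T^3$.

We say that a frame $(z_0,U)$ is \emph{admissible} if $z_0\in\Omega_2$ and $U=(1,0,1)+O(\eta)$ in the frame of $z_0$. In an admissible frame, for $|t|,|x|\le9R$,
\begin{equation}\label{e:adm}
|f-M|\le O(\eta)\vv^{-12},\qquad |\tilde\lambda-1|+|\grad_{t,x}\tilde\lambda|+|\grad_{t,x}\log\tilde N|=O(\eta).
\end{equation}

\subsection{Known estimates for the collision operator}

For functions of $v$ we write
\[
(g,\psi)=\int g\psi M\dd v,\qquad \|g\|^2=\int\vv^\gamma g^2M\dd v,\qquad [g]=g'+g'_*-g-g_* .
\]
Let $P$ be the orthogonal projection for $(\cdot,\cdot)$ onto the span of the collision invariants $1,v,|v|^2$, and let $g^\perp=g-Pg$. We use the coercivity of the linearized operator with constant angular kernel (see \cite{M}): if $\|g\|<\infty$, then
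\begin{equation}\label{e:coercive}
\|g^\perp\|^2\lesssim\iiint|v-v_*|^\gamma[g]^2MM_*\dd\sigma\dd v_*\dd v .
\end{equation}
We also use the standard inequality (compare \cite{DM})
\begin{equation}\label{e:crude}
p\int f^{p-1}Q(f,f)\dd v\le C\iint|v-v_*|^\gamma f^pf_*\dd v_*\dd v .
\end{equation}
To obtain it, fold $b$ onto $\theta\le\pi/2$ and truncate it. By Young's inequality, the left hand side is at most $(p-1)\iiint Bf_*((f')^p-f^p)$. The cancellation lemma of \cite{ADVW} bounds this by the right hand side, uniformly in the truncation.

\section{Viscosity and heat conductivity}

Let $\HH=L^2(\frac14BMM_*\dd\sigma\dd v_*\dd v)$, with scalar product $\langle\cdot,\cdot\rangle$, and let $\HH_0$ be the closure in $\HH$ of $\{[\psi]:\psi\text{ a polynomial}\}$. The functions
\[
\sA_i=\tfrac12v_i(|v|^2-5),\qquad \sB_{ij}=v_iv_j-\tfrac13\delta_{ij}|v|^2
\]
are orthogonal to the collision invariants. By \eqref{e:coercive} and the Riesz theorem, there are unique $\alpha_i,\beta_{ij}\in\HH_0$ such that, for all polynomials $\psi$,
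\begin{equation}\label{e:riesz}
\langle\alpha_i,[\psi]\rangle=(\sA_i,\psi),\qquad\langle\beta_{ij},[\psi]\rangle=(\sB_{ij},\psi).
\end{equation}
The array $\beta$ is symmetric and traceless. By $O(3)$ invariance there are $\kappa,\mu>0$, the heat conductivity and the viscosity, such that for every vector $a$ and every symmetric traceless matrix $S$,
\begin{equation}\label{e:gram}
\|\alpha\cdot a+\beta:S\|_\HH^2=\kappa|a|^2+2\mu|S|^2 .
\end{equation}

It is convenient to use the variables $w=(v+v_*)/\sqrt2$ and $\xi=(v-v_*)/\sqrt2$. Let $\dd\mathcal M$ be the standard Gaussian measure on $\R^6$, let $\Psi_g=g+g_*$, and let $\Pi_l$ be the projection onto spherical harmonics of degree $l$ in $\xi$. A collision only changes the direction of $\xi$, and $\Psi_g$ is even in $\xi$. The Funk--Hecke formula gives, for $\|g\|<\infty$,
\begin{equation}\label{e:spectral}
\|[g]\|_\HH^2=\sum_{l=2,4,\dots}b_l\int|\xi|^\gamma|\Pi_l\Psi_g|^2\dd\mathcal M,\qquad b_l=2^{\gamma/2-1}\int_{\partial B_1}\big(1-P_l(\cos\theta)\big)b\dd\sigma,
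\end{equation}
where $P_l$ is the Legendre polynomial. Since $0\le b_l\lesssim l(l+1)$, we get
\begin{equation}\label{e:upper}
\|[g]\|_\HH^2\lesssim\int|\xi|^{\gamma+2}|\grad_\xi\Psi_g|^2\dd\mathcal M\lesssim\int\vv^3|\grad g|^2M\dd v .
\end{equation}
Cutting off polynomials, we see that every element of $\HH_0$ is a limit of elements $[\psi]$ with $\psi\in C_c^\infty$.

\begin{lemma}\label{l:density}
The identities \eqref{e:riesz} hold for every $\psi$ with $\|\psi\|<\infty$ and $[\psi]\in\HH$.
\end{lemma}

\begin{proof}
Let $\mathcal O_t$ be the Ornstein--Uhlenbeck semigroup, on $\R^3$ or on $\R^6$. It commutes with $\Pi_l$, and $\mathcal O_t\Psi_\psi=\Psi_{\mathcal O_t\psi}$. By the Cauchy--Schwarz inequality and symmetry,
\[
\int|\xi|^\gamma|\mathcal O_t\Psi|^2\dd\mathcal M\le\int|\xi|^\gamma\Psi^2\,\mathcal O_t\big(|\xi|^\gamma\mathcal O_t|\xi|^{-\gamma}\big)\dd\mathcal M .
\]
For $t\le1$ we have $\mathcal O_t|\xi|^{\pm\gamma}\approx(|\xi|+\sqrt t)^{\pm\gamma}$, so the last factor is bounded. Thus $\mathcal O_t$ is uniformly bounded on $L^2(|\xi|^\gamma\dd\mathcal M)$, and by density it tends strongly to the identity as $t\to0$. Dominated convergence in \eqref{e:spectral} gives $[\mathcal O_t\psi]\to[\psi]$ in $\HH$.

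By H\"older's inequality, $\psi\in L^s(M)$ for all $s<2$. Hypercontractivity gives $\mathcal O_{t/2}\psi\in L^2(M)$, so the Hermite components of $\mathcal O_t\psi$ decay exponentially with their degree. Its Hermite series therefore converges in the seminorm on the right of \eqref{e:upper}. So \eqref{e:riesz} holds for $\mathcal O_t\psi$, and we let $t\to0$.
\end{proof}

The next proposition says that the Prandtl number $5\mu/(2\kappa)$ is at least $8/15$.

\begin{prop}\label{p:prandtl}
We have $\kappa\le\frac{75}{16}\mu$. In particular $\kappa<5\mu$.
\end{prop}

\begin{proof}
For $n\ge3$, let $\psi$ be a polynomial of degree at most $n$ such that $[\psi]$ is the orthogonal projection of $\alpha_1$ onto the image of such polynomials. Then $\kappa_n:=\|[\psi]\|_\HH^2=(\sA_1,\psi)$ tends to $\kappa$. The operator $\mathcal N=-\Delta+v\cdot\grad$ does not raise the degree, and $\mathcal N\sA_1=3\sA_1$. Also $\Psi_{\mathcal N\psi}=(\mathcal N_w+\mathcal N_\xi)\Psi_\psi$. Writing $\Psi_l=\Pi_l\Psi_\psi$, we obtain
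\begin{equation}\label{e:number}
3\kappa_n=\langle[\psi],[\mathcal N\psi]\rangle=\sum_lb_l\int|\xi|^\gamma\big(|\grad_w\Psi_l|^2+\Psi_l\,\mathcal N_\xi\Psi_l\big)\dd\mathcal M .
\end{equation}
Since $\grad_w\Psi_\psi=2^{-1/2}\Psi_{\grad\psi}$, the first terms add up to $\frac12\sum_j\|[\partial_j\psi]\|_\HH^2$.

For the second terms, put $r=|\xi|$, $\Xi=r^{\gamma/2}\Psi_l$ and $\Lambda=7/4$. We have $l(l+1)-\gamma^2/4\ge5\ge\Lambda(\Lambda+1)$. Integrating by parts twice,
\begin{align*}
\int r^\gamma\Psi_l\,\mathcal N_\xi\Psi_l\dd\mathcal M
&=\int\Big((\partial_r\Xi)^2+\Big(l(l+1)-\frac{\gamma^2}4\Big)\frac{\Xi^2}{r^2}\Big)\dd\mathcal M\\
&\ge\int\Big((\partial_r\Xi)^2+\Lambda(\Lambda+1)\frac{\Xi^2}{r^2}\Big)\dd\mathcal M
=\int\Big(\Big(\partial_r\Xi-\frac\Lambda r\Xi\Big)^2+\Lambda\Xi^2\Big)\dd\mathcal M .
\end{align*}
There are no boundary terms, because $\Psi_l=O(r^2)$. The second terms in \eqref{e:number} thus add up to at least $\Lambda\kappa_n$, and
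\[
\sum_j\|[\partial_j\psi]\|_\HH^2\le\tfrac52\kappa_n .
\]
Finally, $\sum_j(v_j-\partial_j)\sB_{1j}=\frac43\sA_1$, and $\sum_j\|\beta_{1j}\|_\HH^2=\frac{10}3\mu$ by \eqref{e:gram}. Hence
\[
\tfrac43\kappa_n=\sum_j(\sB_{1j},\partial_j\psi)=\sum_j\langle\beta_{1j},[\partial_j\psi]\rangle\le\big(\tfrac{10}3\mu\cdot\tfrac52\kappa_n\big)^{1/2},
\]
which is $\kappa_n\le\frac{75}{16}\mu$.
\end{proof}

To relate these linear objects to the nonlinear equation, we associate to a function $f(v)$ the quantities
\[
g=2\Big(\sqrt{f/M}-1\Big),\qquad q=2\,\frac{\sqrt{f'f_*'}-\sqrt{ff_*}}{\sqrt{MM_*}}=[g]+\tfrac12(g'g_*'-gg_*).
\]
Then $f=M(1+g+g^2/4)$, and $\|q\|_\HH^2\le D$ by \eqref{e:entropy}.

\begin{lemma}\label{l:near}
Suppose that $|f-M|\le O(\eta)\vv^{-12}$ and $q\in\HH$. Then
\begin{enumerate}
\item[(a)] $\|g\|=o(1)$ and $\int\vv^3g^2M\dd v\le o(1)\|g\|$;
\item[(b)] $\|g^\perp\|\le C\|q\|_\HH+o(1)\|g\|$;
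\item[(c)] $\big|\int Q(f,f)\psi\dd v+\langle q,[\psi]\rangle\big|\le o(1)\|\grad\psi\|_{L^\infty}\|q\|_\HH$ for $\psi\in C_c^\infty$;
\item[(d)] $|(\sA_i,g)-\langle\alpha_i,q\rangle|\le o(1)(\|g\|+\|q\|_\HH)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $Mg^2\le4|f-M|\le O(\eta)\vv^{-12}$. Since $6-\gamma<8$, part (a) follows from the Cauchy--Schwarz inequality. The same bound gives
\begin{equation}\label{e:quad}
\iint|v-v_*|^\gamma g^2g_*^2MM_*\dd v_*\dd v\le O(\eta)\|g\|^2 .
\end{equation}
Together with \eqref{e:coercive} and $\inf b>0$, this proves (b).

For (c), let $s=(ff_*/MM_*)^{1/2}$. The weak form of $Q$ reads $\int Q\psi=-\langle q,\frac12(s+s')[\psi]\rangle$. Now use
\[
MM_*(s-1)^2\le|ff_*-MM_*|\le O(\eta)\vv^{-12}\langle v_*\rangle^{-12},\qquad|[\psi]|\le2\|\grad\psi\|_{L^\infty}|v-v_*|\sin(\theta/2).
\]

If (d) were false, there would be a sequence $f_n$, with $\eta_n\to0$, along which the left hand side is at least a fixed multiple of $a_n=\|g_n\|+\|q_n\|_\HH>0$. Pass to weak limits $g_n/a_n\rightharpoonup g_\infty$ and $q_n/a_n\rightharpoonup q_\infty$. By \eqref{e:quad}, $[g_\infty]=q_\infty\in\HH$. Lemma \ref{l:density} gives $(\sA_i,g_\infty)=\langle\alpha_i,q_\infty\rangle$, a contradiction.
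\end{proof}

\section{The Lyapunov functional as the sum of three terms}

The density of our functional is
\[
e=e_0-\frac{2\kappa}5e_1+e_2 .
\]
The term $e_0$ is a regularization of $\rho e^{\delta h}/\delta$, which for a Maxwellian is a multiple of $\int f^p\dd v$. Under Fourier's law, its production contains a multiple of $\delta\kappa\grad h\cdot\grad\log\Theta$, which has no sign. The term $e_1$ cancels this product, at the price of a fraction $\kappa/(5\mu)$ of the viscous dissipation. The term $e_2$ is needed because the laws of Fourier and Newton hold only up to a time derivative.

\subsection{Averages over many mean free paths}

For $(t,y)\in\Omega$ let
\[
\Phi(t,x,y)=\varphi_r(x-y),\qquad r=R\tilde\lambda(t,y),
\]
and let $\Phi=0$ for other $y$. The radius depends on $y$ and not on $x$, so that $\int\Phi\dd x=1$. Let $(t,x)\in\Omega_1$. If $\Phi(t,x,y)\ne0$, Lemma \ref{l:chain} at $(t,y)$ shows that $|x-y|\le\frac32R\lambda(t,x)$. Thus the restriction to $\Omega$ is invisible, and the quantities below are smooth on $\Omega_1$ (continuous, in the case of $\bar D$). We set
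\[
\tilde\Phi=\frac{\Phi}{\int\Phi\dd y},\qquad\bar f=\int\tilde\Phi f\dd y,\qquad\bar D=\int\Phi D\dd y .
\]
Let $\bar\rho,\bar u,\bar\Theta,\bar h$ be the parameters of $\bar f$, and define
\[
\vartheta=\log\bar\Theta,\qquad\Dt=\partial_t+\bar u\cdot\grad,\qquad G=e^{\delta\bar h}\bar\Theta^{-\gamma/2}.
\]
For $\psi\in C_c^\infty(\R^3)$, the moment
\[
m_\psi=\frac1{\bar\rho}\int\psi\Big(\frac{v-\bar u}{\bar\Theta^{1/2}}\Big)\bar f\dd v-\int\psi M\dd v
\]
vanishes whenever $\bar f$ is a Maxwellian.

Each term $e_i$ will come with a flux $J_i$. Under a change to a frame with parameters $U$, the pair $(e_i,J_i)$ transforms as a density and a flux, with the factor $\rho e^{\delta h}$. Thus $\partial_te_i+\dv J_i$ acquires the factor $\omega\rho e^{\delta h}$. The same is true of
\[
\PP=e^{\delta\bar h}\bar D+G\big(\bar\Theta|\grad\bar h|^2+\bar\Theta|\grad\vartheta|^2+|\grad\bar u|^2\big).
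\]
We may therefore compare these quantities in whichever frame we like.

\subsection{Linearization}

Until the end of section \ref{s:e2}, we work in an admissible frame, at a point with $|t|,|x|\le6R$. By \eqref{e:adm}, both $\Phi$ and $\tilde\Phi$ are supported in $y\in B_{2R}(x)$, and
\begin{equation}\label{e:kernelclose}
\Phi,\ \tilde\Phi=\varphi_R(x-y)+O(\eta)\quad\text{together with their first derivatives in }(t,x,y).
\end{equation}
With $g$ and $q$ as in Lemma \ref{l:near}, let $\bar g=\varphi_R*_xg$ and $\bar q=\int\tilde\Phi q\dd y$. We put
\[
\chi^2=\int_{B_{2R}(x)}\|g\|^2\dd y,\qquad d^2=\bar D,\qquad\Gamma^2=|\grad\bar h|^2+|\grad\vartheta|^2+|\grad\bar u|^2,\qquad Y=\alpha\cdot\grad\vartheta+\beta:\grad\bar u .
\]
Then $\chi=o(1)$ and $\|\bar q\|_\HH^2\le(1+o(1))d^2$. The number $d$ need not be small. We write $X\simeq X'$ if
\[
|X-X'|\le C'R^{-1}d+o(1)(\chi+d),
\]
where $C'$ may depend on the test functions but not on $R$.

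\begin{lemma}\label{l:linear}
Write $P\bar g=\hat\rho+\hat u\cdot v+\frac12\hat\vartheta(|v|^2-3)$.
\begin{enumerate}
\item[(a)] The gradients of $(\bar h,\bar u,\vartheta)$ and of $(\hat\rho-\frac32\hat\vartheta,\hat u,\hat\vartheta)$ differ by $o(1)\chi$. In particular $\Gamma\le C_R\chi$.
\item[(b)] The functions $\bar h,\bar u,\vartheta$ and their first derivatives are $O(\eta)$, and
\[
\Dt\bar h\simeq0,\qquad\Dt\vartheta\simeq-\tfrac23\dv\bar u,\qquad\Dt\bar u\simeq-\grad\bar h-\tfrac52\grad\vartheta .
\]
\item[(c)] For $\psi\in C_c^\infty$ we have $m_\psi=O(\eta)$, $\grad m_\psi\simeq0$ and $\Dt m_\psi\simeq-\langle\bar q+Y,[\psi]\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\bar f-M=\int\tilde\Phi(f-M)\dd y$. If $|\psi|\lesssim\vv^3$, then \eqref{e:kernelclose} and Lemma \ref{l:near}(a) give
\begin{equation}\label{e:dx}
\grad\int\psi\bar f\dd v=\grad(\psi,\bar g)+o(1)\chi .
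\end{equation}
The conserved moments of $\bar f$ are within $O(\eta)$ of those of $M$, so (a) follows from the chain rule.

Next, let $\psi$ be a collision invariant or a function in $C_c^\infty$. By the equation,
\[
\partial_t\int\psi\bar f\dd v=\iint\big(\partial_t\tilde\Phi+v\cdot\grad_y\tilde\Phi\big)\psi\,(f-M)\dd v\dd y+\iint\tilde\Phi\,Q(f,f)\psi\dd v\dd y .
\]
For collision invariants this is $O(\eta)$, as are the space derivatives. This proves the first claim in (b). In both cases, \eqref{e:kernelclose} and Lemma \ref{l:near}(a),(c) give
\begin{equation}\label{e:dt}
\partial_t\int\psi\bar f\dd v=-(\psi,v\cdot\grad\bar g)-\langle\bar q,[\psi]\rangle+o(1)(\chi+d).
\end{equation}
Since $\int|\grad\varphi|^2/\varphi<\infty$, we have
\[
\|\grad\bar g^\perp\|^2\le\frac C{R^2}\int\varphi_R(x-y)\|g^\perp\|^2\dd y\le\frac C{R^2}\int\Phi\|g^\perp\|^2\dd y+o(1)\chi^2\le\frac C{R^2}d^2+o(1)\chi^2,
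\]
where the last step is Lemma \ref{l:near}(b). So up to $\simeq$, we may replace $\bar g$ by $P\bar g$ in \eqref{e:dx} and \eqref{e:dt}. We may also replace $\partial_t$ by $\Dt$, because $\bar u=O(\eta)$. Taking $\psi=1$, $v$ and $(|v|^2-3)/3$ gives
\[
\Dt\bar\rho\simeq-\dv\hat u,\qquad\Dt\bar u\simeq-\grad(\hat\rho+\hat\vartheta),\qquad\Dt\vartheta\simeq-\tfrac23\dv\hat u .
\]
With (a), this proves (b).

For (c), regard $m_\psi$ as a functional of $\bar f$. Its differential is integration against $\bar\rho^{-1}\psi((v-\bar u)/\bar\Theta^{1/2})$ plus a collision invariant. At $\bar f=M$ this sum equals $\psi^\perp$, because $m_\psi$ vanishes on Maxwellians. At our $\bar f$ it differs from $\psi^\perp$ by a collision invariant of size $O(\eta)$, plus a function of size $O(\eta)$ in $C^1$ supported in a fixed ball. The estimates \eqref{e:dx} and \eqref{e:dt} are uniform on bounded sets of such functions. Hence $\grad m_\psi\simeq\grad(\psi^\perp,P\bar g)=0$, and
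\[
\Dt m_\psi\simeq-(\psi^\perp,v\cdot\grad P\bar g)-\langle\bar q,[\psi]\rangle=-(\psi,\sA\cdot\grad\hat\vartheta+\sB:\grad\hat u)-\langle\bar q,[\psi]\rangle .
\]
We conclude by (a) and Lemma \ref{l:density}.
\end{proof}

In the next two sections, $\mathrm{Err}$ stands for any quantity such that
\[
|\mathrm{Err}|\le C'R^{-1}(d^2+\Gamma^2)+o(1)(\chi^2+d^2).
\]

\section{The term $e_0$}

For this term we need an exact balance law, since an error that is linear in $g$ could not be absorbed. Let $h_0=\int M\log M$ and define
\[
\varrho=\iint\Phi f\dd v\dd y,\qquad\hh=\frac1\varrho\iint\Phi f(\log f-h_0)\dd v\dd y,\qquad e_0=\frac1\delta\varrho\,e^{\delta\hh}.
\]
The kernel satisfies
\begin{equation}\label{e:V}
(\partial_t+v\cdot\grad_y)\Phi=-\dv_x(\Phi V),\qquad\text{where } V=v+\frac{x-y}r(\partial_tr+v\cdot\grad_yr).
\end{equation}
Accordingly, we set
\[
\mathsf w=\frac1\varrho\iint\Phi Vf\dd v\dd y,\qquad j=\iint\Phi Vf(\log f-h_0-\hh)\dd v\dd y,\qquad J_0=\mathsf w\,e_0+e^{\delta\hh}j .
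\]

\begin{lemma}\label{l:e0}
We have $e_0=1/\delta+o(1)$, $J_0=o(1)$, and
\[
\partial_te_0+\dv J_0=-\delta\langle\alpha\cdot\grad\bar h,\bar q\rangle-d^2+\mathrm{Err}.
\]
\end{lemma}

\begin{proof}
By \eqref{e:V}, the conservation of mass and \eqref{e:entropy} become
\[
\partial_t\varrho+\dv(\varrho\mathsf w)=0,\qquad\varrho(\partial_t+\mathsf w\cdot\grad)\hh+\dv j=-\bar D .
\]
Therefore
\begin{equation}\label{e:e0}
\partial_te_0+\dv J_0=e^{\delta\hh}\big(\delta j\cdot\grad\hh-\bar D\big).
\end{equation}
To linearize the right hand side, write
\[
f(\log f-h_0)=\tfrac12(3-|v|^2)M+\tfrac12(5-|v|^2)(f-M)+E,\qquad E=f\log(f/M)-f+M .
\]
Since $f$ is bounded and $s\log s-s+1\lesssim(\sqrt s-1)^2(1+\log_+s)$, we have $0\le E\lesssim\vv^2g^2M$. The first term is orthogonal to $1$ and $v$, and $V$ is affine in $v$, so it contributes neither to $\hh$ nor to $j$. Moreover, $V=v+O(\eta)\vv$, and $\varrho-1$, $\grad\varrho$, $\mathsf w$ are $O(\eta)$. Using \eqref{e:kernelclose} and Lemma \ref{l:near}(a), we get $|\hh|\le C_R\chi$ and
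\[
\grad\hh=\grad\big(\tfrac12(5-|v|^2),\bar g\big)+o(1)\chi=\grad\bar h+o(1)\chi,\qquad j=-(\sA,\bar g)+o(1)\chi .
\]
By Lemma \ref{l:near}(d), $(\sA,\bar g)=\langle\alpha,\bar q\rangle+o(1)(\chi+d)$. We substitute in \eqref{e:e0}.
\end{proof}

\section{The terms $e_1$ and $e_2$}\label{s:e2}

We define
\[
e_1=G\dv\bar u,\qquad J_1=\bar u\,e_1-G\,\Dt\bar u .
\]
Let $S$ be the symmetric traceless part of $\grad\bar u$, and $S^a$ its antisymmetric part.

\begin{lemma}\label{l:e1}
We have $e_1,J_1=o(1)$, and
\[
\partial_te_1+\dv J_1=\frac{2+\gamma}3(\dv\bar u)^2-|S|^2+|S^a|^2+\Big(\delta\grad\bar h-\frac\gamma2\grad\vartheta\Big)\cdot\Big(\grad\bar h+\frac52\grad\vartheta\Big)+\mathrm{Err}.
\]
\end{lemma}

\begin{proof}
Since $\dv\Dt\bar u=\Dt\dv\bar u+\operatorname{tr}((\grad\bar u)^2)$, the second derivatives cancel and
\[
\partial_te_1+\dv J_1=(\Dt G)\dv\bar u-\grad G\cdot\Dt\bar u+G\big(\tfrac23(\dv\bar u)^2-|S|^2+|S^a|^2\big).
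\]
Now use $\log G=\delta\bar h-\frac\gamma2\vartheta$ and Lemma \ref{l:linear}(b).
\end{proof}

Given $\eps>0$, choose test functions $\psi_i,\psi_{ij}\in C_c^\infty$ with $\|[\psi_i]-\alpha_i\|_\HH\le\eps$ and $\|[\psi_{ij}]-\beta_{ij}\|_\HH\le\eps$. We define four vector fields and four functions by
\[
Z_0=-G\bar\Theta^{1/2}(m_{\psi_j})_{j},\quad F_0=\delta\bar h-2\vartheta,\qquad Z_i=2G(m_{\psi_{ij}})_{j},\quad F_i=\bar u_i\quad(i=1,2,3),
\]
and set
\[
e_2=\sum_{i=0}^3Z_i\cdot\grad F_i,\qquad J_2=\bar u\,e_2-\sum_{i=0}^3Z_i\,\Dt F_i .
\]

\begin{lemma}\label{l:e2}
We have $e_2,J_2=o(1)$, and
\[
\partial_te_2+\dv J_2\le\langle\bar q+Y,\ \delta\alpha\cdot\grad\bar h-2Y\rangle+C\eps(d^2+\Gamma^2)+\mathrm{Err}.
\]
\end{lemma}

\begin{proof}
Commuting $\Dt$ with $\grad$, we find the identity
\[
\partial_te_2+\dv J_2=\sum_i\Big(\big(\Dt Z_i+Z_i\dv\bar u-(Z_i\cdot\grad)\bar u\big)\cdot\grad F_i-(\dv Z_i)\,\Dt F_i\Big).
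\]
By Lemma \ref{l:linear}, $m_\psi=O(\eta)$ and $\dv Z_i\simeq0$, while $\Dt F_i\simeq$ a quantity bounded by $C\Gamma$. Every term thus belongs to $\mathrm{Err}$, except those in which $\Dt$ falls on some $m_\psi$. By Lemma \ref{l:linear}(c), these add up to
\[
\Big\langle\bar q+Y,\ \sum_j[\psi_j]\,\partial_j(\delta\bar h-2\vartheta)-2\sum_{i,j}[\psi_{ij}]\,\partial_j\bar u_i\Big\rangle+\mathrm{Err}.
\]
The second factor is within $C\eps\Gamma$ of $\delta\alpha\cdot\grad\bar h-2Y$, and $\|\bar q+Y\|_\HH\lesssim d+\Gamma$.
\end{proof}

We now add the three terms. Let $J=J_0-\frac{2\kappa}5J_1+J_2$.

\begin{prop}\label{p:pointwise}
One can choose $\eps$, $R$ and $c_0>0$, depending only on $B$, $k$ and $p$, so that
\[
\RR:=\partial_te+\dv J+c_0\PP\le o(1)\chi^2 .
\]
\end{prop}

\begin{proof}
By \eqref{e:gram},
\[
-\delta\langle\alpha\cdot\grad\bar h,\bar q\rangle-\|\bar q\|_\HH^2+\langle\bar q+Y,\delta\alpha\cdot\grad\bar h-2Y\rangle
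=\delta\kappa\grad\bar h\cdot\grad\vartheta-\kappa|\grad\vartheta|^2-2\mu|S|^2-\|\bar q+Y\|_\HH^2 .
\]
The first term on the right is cancelled by the contribution of $e_1$. Lemmas \ref{l:e0}, \ref{l:e1} and \ref{l:e2} give
\[
\partial_te+\dv J\le-\mathcal Q-\|\bar q+Y\|_\HH^2-\big(d^2-\|\bar q\|_\HH^2\big)+C\eps(d^2+\Gamma^2)+\mathrm{Err},
\]
where
\begin{align*}
\mathcal Q={}&\Big(2\mu-\frac{2\kappa}5\Big)|S|^2+\frac{2\kappa}5|S^a|^2+\frac{2\kappa}{15}(2+\gamma)(\dv\bar u)^2\\
&+\kappa\Big(\frac{2\delta}5|\grad\bar h|^2-\frac\gamma5\grad\bar h\cdot\grad\vartheta+\Big(1-\frac\gamma2\Big)|\grad\vartheta|^2\Big).
\end{align*}
The first coefficient is positive by Proposition \ref{p:prandtl}, and the third because $\gamma>-2$. The form in the second line is positive definite, since $\delta\ge2$ and $-2<\gamma\le1$. Thus $\mathcal Q\ge c\Gamma^2$. We also have
\[
d^2-\|\bar q\|_\HH^2\ge-o(1)d^2,\qquad d^2\le\big(d^2-\|\bar q\|_\HH^2\big)+2\|\bar q+Y\|_\HH^2+C\Gamma^2 .
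\]
It follows that, for some $c_0>0$ independent of $\eps$ and $R$,
\[
\partial_te+\dv J\le\big(-4c_0+C\eps+C'R^{-1}+o(1)\big)(d^2+\Gamma^2)+o(1)\chi^2 .
\]
Choose $\eps$ with $C\eps\le c_0$. This fixes the test functions and $C'$. Then choose $R$ with $C'/R\le c_0$. Since $\PP=(1+o(1))(d^2+\Gamma^2)$, the proof is complete.
\end{proof}

\section{Bounds in $L^p$}

It remains to absorb the error $\chi^2$. This cannot be done at a fixed time, but it can on average over one collision time. For $z\in\Omega$, let $\mathcal Z_s(z)$ be the set given by $(-s,0)\times B_s$ in the frame of $z$.

\begin{lemma}\label{l:cell}
Let $z=(t,x)\in\Omega_2$ with $t\ge2/\omega(z)$. Then
\[
\int_{\mathcal Z_{1/2}(z)}\RR_+\le o(1)\int_{\mathcal Z_{6R}(z)\cap\{t>0\}}\PP .
\]
\end{lemma}

\begin{proof}
Let $\mathcal C=(-1,0)\times B_{3R}$. We first choose a good frame. Measure parameters in the frame of $z$. To each $U$ with $|U-(1,0,1)|\le1/10$, associate the parameters of the average of $f$ over the set that the frame $(z,U)$ calls $\mathcal C$. This map is continuous, and by Lemma \ref{l:chain} its values are $(1,0,1)+O(\eta)$. By Brouwer's theorem it has a fixed point. In the corresponding frame, which is admissible,
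\[
\int_{\mathcal C}\int(1,v,|v|^2)(f-M)\dd v\dd x\dd t=0 .
\]

We work in this frame. Let $X^2=\int_{\mathcal C}\|g\|^2$ and $I^2=\int_{(-1,0)\times B_{5R}}\PP$. Since $\int\Phi\dd x=1$, we have $\int_{\mathcal C}D\le2I^2$. We estimate the three terms on the right hand side of Lemma \ref{l:poincare}, for $W=Pg$. By the choice of frame and Lemma \ref{l:near}(a), $|\int_{\mathcal C}W|\le o(1)X$. By Lemma \ref{l:linear}(a),
\[
\|\grad\varphi_R*W\|_{L^2((-1,0)\times B_1)}\le CI+o(1)X .
\]
Finally, for $\psi\in C_c^\infty(\R^3)$ the equation reads
\[
\big(\psi,(\partial_t+v\cdot\grad)W\big)=\int Q(f,f)\psi\dd v-\partial_t\big(\psi,g^\perp+\tfrac14g^2\big)-\dv\big(v\psi,g^\perp+\tfrac14g^2\big).
\]
By Lemma \ref{l:near}, the norm of the right hand side in $H^{-1}(\mathcal C)$ is at most $C_RI+o(1)X$. Finitely many $\psi$ determine a cubic polynomial in $v$, so the same bound holds for $(\partial_t+v\cdot\grad)W$.

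Lemma \ref{l:poincare} and Lemma \ref{l:near}(b) now give $X\le C_RI+o(1)X$, and hence $X\le C_RI$. By Proposition \ref{p:pointwise},
\[
\int_{(-1,0)\times B_1}\RR_+\le o(1)X^2\le o(1)I^2 .
\]
The domain on the left contains $\mathcal Z_{1/2}(z)$. The domain in $I$ is contained in $\mathcal Z_{6R}(z)\cap\{t>0\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Lp}]
If $K=0$, let $\zeta=1$. Otherwise let $\zeta=\zeta_0(\tilde N/(C_1K))$ on $\Omega$ and $\zeta=0$ elsewhere, where $\zeta_0$ is smooth and increases from $0$ on $[0,5]$ to $1$ on $[8,\infty)$. Then $\zeta$ is smooth, is supported in $\Omega_2$, and equals one on $\Omega_3$. Put
\[
F=\int f^p\dd v,\qquad c_p=\delta\int M^p\dd v,\qquad\mathcal E(t)=\int_{\T^3}\big(\zeta c_pe+(1-\zeta)F\big)\dd x .
\]
On $\Omega_2$ we have $F\approx\rho e^{\delta h}$ and $c_pe=(1+o(1))F$. Therefore
\begin{equation}\label{e:equiv}
\mathcal E(t)=(1+o(1))\|f(t)\|_{L^p}^p .
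\end{equation}

\smallskip
\noindent\textbf{$\circ$ The region where $f$ is bounded.}
On $\Omega\setminus\Omega_5$ we have $N_U\lesssim K$. Since $k>3+\gamma$ and $pk>3$, it follows that
\begin{equation}\label{e:low}
\omega\rho e^{\delta h}=e^h\Theta^{(3+\gamma)/2}\cdot e^{ph}\Theta^{3/2}\lesssim K^{p+1}\qquad\text{on }\Omega\setminus\Omega_5 .
\end{equation}
In the frame of a point of $\Omega_2$, the quantities $e$, $J$, $\int\vv f^p\dd v$ and $\grad_{t,x}\zeta$ are bounded. So all the terms in $\mathcal E'$ in which $\zeta$ is differentiated are bounded by $CK^{p+1}$. Where $\zeta<1$ we have $f\lesssim K\vv^{-k}$, and the right hand side of \eqref{e:crude} is at most $CK^{p+1}$. Integrating up to a time $t_1<T$,
\begin{equation}\label{e:main}
\mathcal E(t_1)+c_pc_0\int_0^{t_1}\!\!\int\zeta\PP\le\mathcal E(0)+c_p\int_0^{t_1}\!\!\int\zeta\RR_++CK^{p+1}t_1 .
\end{equation}
By Proposition \ref{p:pointwise},
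\begin{equation}\label{e:Rcrude}
\RR_+\le o(1)\,\omega\rho e^{\delta h}\qquad\text{on }\Omega_2 .
\end{equation}
By \eqref{e:low}, the part of the integral of $\zeta\RR_+$ outside $\Omega_5$ is at most $CK^{p+1}t_1$. We split the rest into the set $\Sigma=\{z\in\Omega_5:4/\omega(z)\le t\le t_1-4/\omega(z)\}$ and two layers.

\smallskip
\noindent\textbf{$\circ$ The interior.}
Divide the inequality of Lemma \ref{l:cell} by $|\mathcal Z_1(z)|\approx\lambda^3/\omega$. Integrate it over one period of the set of $z\in\Omega_4$ with $2/\omega(z)\le t\le t_1$, and exchange the order of integration using periodicity. By Lemma \ref{l:chain}, the frames of $z$ and of any $z'\in\mathcal Z_{6R}(z)$ have the same parameters up to $O(\eta)$.

If $z'\in\Sigma$, then every $z$ in $(1/8,1/4)\times B_{1/4}$, in the frame of $z'$, belongs to the domain of integration and has $z'\in\mathcal Z_{1/2}(z)$. So $\RR_+(z')$ is counted with weight at least $c$. Conversely, if $z\in\Omega_4$ and $z'\in\mathcal Z_{6R}(z)$, then $\zeta(z')=1$, and $z$ lies in $\{|t|,|x|\le7R\}$ in the frame of $z'$. So $\PP(z')$ is counted with weight at most $C_R\,\zeta(z')$. We obtain
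\[
\int_\Sigma\RR_+\le o(1)\int_0^{t_1}\!\!\int\zeta\PP,
\]
which is absorbed by the left hand side of \eqref{e:main}.

\smallskip
\noindent\textbf{$\circ$ The initial and final layers.}
Let $s\in\{0,t_1\}$, and let $L_s$ be the set of $z=(t,x)\in\Omega_5$ with $|t-s|\le4/\omega(z)$. For $z\in L_s$, Lemma \ref{l:chain} gives
\[
\omega\rho e^{\delta h}\lesssim\frac\omega{\lambda^3}\int_{|y-x-(s-t)u|<\lambda}F(s,y)\dd y,
\]
with all parameters evaluated at $z$. For a fixed $y$, the points $z$ involved lie in $\{|t|,|x|\le5\}$ in the frame of $(s,y)$, and their parameters agree with those of $(s,y)$ up to $O(\eta)$. Exchanging the integrals again and using \eqref{e:Rcrude},
\[
\int_{L_s}\RR_+\le o(1)\|f(s)\|_{L^p}^p .
\]

Inserting these bounds and \eqref{e:equiv} in \eqref{e:main}, we arrive at
\[
(1-o(1))\|f(t_1)\|_{L^p}^p\le(1+o(1))\|f(0)\|_{L^p}^p+CK^{p+1}t_1 .\qedhere
\]
\end{proof}

\begin{remark}
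The proof shows that the factor $2$ in Theorem \ref{t:Lp} can be replaced by any number larger than one, if $\eta$ is reduced. It gives no control of $\eta$ as $p\to\infty$.
\end{remark}

\begin{remark}
For $\gamma<-2$ the coefficient of $(\dv\bar u)^2$ in $\mathcal Q$ is negative, and a monatomic gas has no bulk viscosity to compensate for it. We do not know whether Theorem \ref{t:Lp} holds in that range.
\end{remark}

\section{Bounds in $L^\infty$}

Theorem \ref{t:Linfty-intro} is the case $n=3$ of part (i) below.

\begin{thm}\label{t:Linfty}
Assume \eqref{e:kernel}. There is $\eta>0$, depending only on $B$ and $k$, with the following property. Let $f$ satisfy \eqref{e:hyp} for some $K$ and some $T<\infty$. Assume one of the following.
\begin{enumerate}
\item[(i)] The solution depends on only $n\in\{1,2,3\}$ of the space variables, and $\gamma<5/n-2$.
\item[(ii)] The temperature is bounded on the set $\{N>K\}$.
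\end{enumerate}
Then $\vv^kf$ is bounded in $[0,T)\times\T^3\times\R^3$.
\end{thm}

\begin{proof}
We use Theorem \ref{t:Lp} with an exponent $p\ge6$ that depends only on $\gamma$ and is chosen below. In this proof, constants may depend on $f(0)$, $K$, $T$ and the bound in (ii). In case (ii) we set $n=3$.

We first bound the collision frequency. At a point of $\Omega$, the solution is close to one Maxwellian on a ball of radius $\lambda$. The conservation of energy and Theorem \ref{t:Lp} give
\[
\rho\Theta\min(\lambda,1)^n\le C,\qquad\rho e^{\delta h}\min(\lambda,1)^n\le C .
\]
Let $m=n$ if $\lambda<1$, and $m=0$ otherwise. In terms of $a=\Theta^{1/2}$ we have $\rho=\omega a^{-\gamma}$, $\lambda=a/\omega$ and $e^h=\omega a^{-3-\gamma}$. The two inequalities become
\[
a^{2-\gamma+m}\le C\omega^{m-1},\qquad\omega^{p-m}\le Ca^{p(3+\gamma)-3-m}.
\]
The last exponent is positive. In case (ii), the second inequality already bounds $\omega$. In case (i) we eliminate $a$ and get
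\[
\omega^{p-m}\le C\,\omega^{(m-1)(p(3+\gamma)-3-m)/(2-\gamma+m)} .
\]
The inequality $(m-1)(3+\gamma)<2-\gamma+m$ is equivalent to $m(2+\gamma)<5$, which holds by assumption. For $p$ large, the exponent on the left is therefore the larger one. In both cases we conclude that $\omega\le C$ on $\Omega$.

By Lemma \ref{l:scale}, it follows that $|(\partial_t+u\cdot\grad)\log\tilde N|\le C_2$ on $\Omega$ for some constant $C_2$. Suppose that $e^{-(C_2+1)t}\tilde N$ reaches, for the first time, a value larger than both $2C_1K$ and its initial supremum. This happens at a point of $\Omega_1$, since the closure of $\Omega_1$ in $[0,T)\times\T^3$ lies in $\Omega$. At that point $\grad\tilde N=0$ and $\partial_t\log\tilde N\ge C_2+1$, a contradiction. Thus $N\approx\tilde N$ is bounded on $\Omega$. Outside $\Omega$ we have $N\le C_0K$.
\end{proof}

\appendix

\section{A Poincar\'e inequality for infinitesimal Maxwellians}

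The lemma below is a local form of the familiar estimate for the macroscopic equations (compare \cite{G}). We use the inequality of Ne\v cas \cite{N}: on a bounded Lipschitz domain, for every integer $m\le0$,
\[
\|u\|_{H^m}\le C\big(\|u\|_{H^{m-1}}+\|\grad u\|_{H^{m-1}}\big).
\]
Norms of polynomials in $v$ are the norms of their coefficients.

\begin{lemma}\label{l:poincare}
Let $\mathcal C=(-1,0)\times B_{3R}$ and $W=a+\mathbf b\cdot v+c|v|^2$, with $a,\mathbf b,c\in L^2(\mathcal C)$. Then
\[
\|W\|_{L^2(\mathcal C)}\le C_R\Big(\|(\partial_t+v\cdot\grad)W\|_{H^{-1}(\mathcal C)}+\Big|\int_{\mathcal C}W\Big|+\|\grad\varphi_R*W\|_{L^2((-1,0)\times B_1)}\Big).
\]
\end{lemma}

\begin{proof}
The coefficients of $(\partial_t+v\cdot\grad)W$ are
\[
E_0=\partial_ta,\qquad E_i=\partial_ia+\partial_t\mathbf b_i,\qquad E_{ij}=\tfrac12(\partial_i\mathbf b_j+\partial_j\mathbf b_i)+\delta_{ij}\partial_tc,\qquad E_i'=\partial_ic .
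\]
Every $\partial_j\partial_l\mathbf b_i$ is a combination of space derivatives of the symmetric gradient of $\mathbf b$, and hence of first derivatives of the $E$'s. Moreover,
\[
\partial_t^2\mathbf b_i=\partial_tE_i-\partial_iE_0,\qquad\partial_t^3c=\partial_t^2E_{11}-\partial_1\partial_t^2\mathbf b_1,\qquad\partial_i\partial_j\partial_la=\partial_j\partial_lE_i-\partial_t\partial_j\partial_l\mathbf b_i .
\]
So every third derivative of $W$ in $(t,x)$ is a combination of second derivatives of the $E$'s. Three applications of the inequality of Ne\v cas give
\[
\|W\|_{L^2(\mathcal C)}\le C_R\big(\|(\partial_t+v\cdot\grad)W\|_{H^{-1}(\mathcal C)}+\|W\|_{H^{-1}(\mathcal C)}\big).
\]

Suppose the lemma fails along a sequence with unit norm in $L^2$. By the last inequality and the compactness of $L^2\subset H^{-1}$, a subsequence converges strongly to some $W\neq0$ for which the right hand side of the lemma vanishes. The third derivatives of $W$ are zero, so $W$ is a polynomial. Convolution with $\varphi_R$ is injective on polynomials, so $\grad W=0$. Then $\partial_tW=0$ as well. Thus $W$ is a constant with mean zero, a contradiction.
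\end{proof}

\end{document}
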